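\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[lem]{Example}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IH}{\mathbb H}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}

\title[Discs in the Heisenberg group]{The critical modulus of continuity for discs in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every $2/3$-H\"older map from a disc to the Heisenberg group factors through a tree. This settles the H\"older extension problem at the one exponent not covered by the theorems of Z\"ust and of Wenger and Young.

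The conclusion persists for the weaker modulus of continuity $r^{2/3}\log^\gamma(1/r)$ if $\gamma<1/111$. In contrast, we fill every Lipschitz loop by a disc of modulus $r^{2/3}\log^{16}(1/r)$.

Thus the transition from rigidity to flexibility takes place at a positive and finite power of the logarithm.
\end{abstract}

\maketitle

\section{Introduction}

The study of H\"older maps from Euclidean space to the Heisenberg group $\IH$, equipped with its Carnot--Carath\'eodory metric $d$, goes back to Gromov \cite{Gro96}. He proved that there is no $\alpha$-H\"older embedding of a disc for $\alpha>2/3$; see also \cite{LDZ13}. Although $\IH$ is contractible and contains many Lipschitz loops, filling them by regular discs is therefore a delicate matter.

A Lipschitz map from a disc to $\IH$ factors through a tree by \cite{WY14}, and Z\"ust \cite{Zus15} extended this to $\alpha$-H\"older maps with $\alpha>2/3$. Such a disc cannot bound a simple closed curve. On the other hand, Wenger and Young \cite{WY18} showed that every Lipschitz loop bounds an $\alpha$-H\"older disc for each $\alpha<2/3$. Neither argument reaches $\alpha=2/3$: the first needs a quantity to tend to zero which is then merely bounded, and the second loses a constant factor in each of infinitely many steps.

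We decide the remaining case and locate the transition on a finer scale. For $\gamma\geq0$ put
\[
\omega_\gamma(r)=r^{2/3}\log^\gamma(e+1/r).
\]
A map $f$ \emph{has modulus $\omega_\gamma$} if $d(f(u),f(v))\leq C\,\omega_\gamma(\operatorname{dist}(u,v))$ for some constant $C$ and all $u,v$. For $\gamma=0$ these are the $2/3$-H\"older maps. By a \emph{tree} we mean a dendrite, that is, a compact, connected and locally connected metric space which contains no simple closed curve.

Our first result is the subject of Section~\ref{sect: rigidity}.

\begin{thm}\label{thm: rigid}
Let $M$ be a compact simply connected Riemannian manifold, possibly with boundary, and let $f\colon M\to\IH$ have modulus $\omega_\gamma$ with $0\leq\gamma<1/111$. Then $f$ is a composition of continuous maps $M\to T\to\IH$, where $T$ is a tree.
\end{thm}

As in \cite{Zus15}, the obstruction is the first moment of the winding number of a loop. At the critical exponent the moments of the dyadic squares in a disc form a bounded martingale, and scaling alone does not force it to vanish. The new ingredient is an inequality for horizontal loops (Proposition~\ref{prop: front}), which says that this martingale must oscillate at every scale unless it is small. Orthogonality of the scales then produces the logarithm, much as in the work of Berdnikov, Guth and Manin on degrees of Lipschitz maps \cite{BGM24}.

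In Section~\ref{sect: filling} we show that a larger power of the logarithm leaves enough room to fill all loops.

\begin{thm}\label{thm: flexible}
Every Lipschitz map $S^1\to\IH$ extends to a map of the closed disc with modulus $\omega_{16}$.
\end{thm}

We follow the recursive scheme of Wenger and Young, but change the presentation of the integral Heisenberg group at every step. With longer and longer relators the constant loss disappears.

Together the two theorems give the following picture.

\begin{cor}\label{cor: threshold}
\leavevmode
\begin{enumerate}
\item No simple closed curve in $\IH$ bounds a disc of modulus $\omega_\gamma$ with $\gamma<1/111$.
\item Let $0<\alpha\leq1$. Every Lipschitz loop in $\IH$ bounds an $\alpha$-H\"older disc if and only if $\alpha<2/3$.
\item The infimum $\gamma_*$ of all $\gamma$ such that every Lipschitz loop bounds a disc of modulus $\omega_\gamma$ satisfies $1/111\leq\gamma_*\leq16$.
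\end{enumerate}
\end{cor}

For $\alpha\neq2/3$ the second item is due to \cite{Zus15} and \cite{WY18}. As far as we know, the case $\alpha=2/3$ and both bounds in the third item are new. We have not tried to optimise the exponents, and we do not determine $\gamma_*$.

Apart from the conventions in Section~\ref{sect: conventions}, the two halves of the paper do not depend on each other. Section~\ref{sect: rigidity} is analytic and rests on Young's inequality. Section~\ref{sect: filling} is combinatorial and ends with the proof of Corollary~\ref{cor: threshold}.

\section{Moments of horizontal loops}\label{sect: rigidity}

After fixing notation, we attach a vector in $\IR^2$ to every horizontal loop and estimate one of its components. We then apply the estimate to all dyadic squares in a disc.

\subsection{The Heisenberg group}\label{sect: conventions}

We realise $\IH$ as $\IR^3$ with the product
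\[
(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+xy').
\]
A Lipschitz curve in $\IR^3$ is \emph{horizontal} if $dz=x\,dy$ along it, and its length is that of its projection to the $(x,y)$-plane. The associated length metric $d$ is left-invariant, complete and geodesic, and its Lipschitz curves are the horizontal ones. The dilation $\delta_t(x,y,z)=(tx,ty,t^2z)$ multiplies $d$ by $t$. Every rotation of the $(x,y)$-plane lifts to an isometric automorphism of $\IH$. Integrating along a geodesic shows that points at distance at most $\rho$ satisfy
\begin{equation}\label{eq: box}
|x'-x|\leq\rho,\qquad |y'-y|\leq\rho,\qquad |z'-z-x(y'-y)|\leq\rho^2.
\end{equation}

The letter $C$ denotes constants which may change from line to line. They are absolute unless stated otherwise. We use without comment that $\omega_\gamma(r')\leq C_\gamma\,\omega_\gamma(r)$ for $r'\leq r$, and that $\omega_\gamma(Lr)\leq L^{2/3}\omega_\gamma(r)$ for $L\geq1$.

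\subsection{Young integrals and moments}

Write $[g]_\alpha$ for the $\alpha$-H\"older seminorm of a function on an interval, and $[g]=[g]_{2/3}$. Young \cite{You36} proved that for $\alpha>1/2$ the Stieltjes integral of two $\alpha$-H\"older functions exists and satisfies
\begin{equation}\label{eq: young}
\Bigl|\int_s^t g\,dh-g(s)\bigl(h(t)-h(s)\bigr)\Bigr|\leq C_\alpha[g]_\alpha[h]_\alpha|t-s|^{2\alpha}.
\end{equation}
Hence smooth $1$-forms on $\IR^3$ can be integrated along $\alpha$-H\"older curves. These integrals obey the fundamental theorem of calculus, and they are continuous under uniform convergence of curves with bounded $\alpha$-H\"older norms.

\begin{lem}\label{lem: interpolation}
Let $g,h\colon[0,1]\to\IR$ satisfy $|g|\leq\xi$ and $[g]\leq\eta$, where $0<\xi\leq\eta$. Then $\bigl|\int_0^1g\,dh\bigr|\leq C\sqrt{\xi\eta}\,[h]$.
\end{lem}

\begin{proof}
Applying \eqref{eq: young} on $N$ intervals of equal length gives the bound $(\xi N^{1/3}+C\eta N^{-1/3})[h]$. Take $N=\lceil(\eta/\xi)^{3/2}\rceil$.
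\end{proof}

For a closed horizontal curve $\sigma$ we define its \emph{moment} by
\[
\mu(\sigma)=\bigl(\mu_1(\sigma),\mu_2(\sigma)\bigr)=\Bigl(\tfrac12\int_\sigma x^2\,dy,\ \int_\sigma xy\,dy\Bigr).
\]
For a linear function $\ell=v_1x+v_2y$, the number $v_1\mu_1+v_2\mu_2$ is the integral over $\sigma$ of any primitive of $\ell\,dx\wedge dy$ on the $(x,y)$-plane. Therefore $\mu$ transforms as a vector under rotations, and it is multiplied by $t^3$ under $\delta_t$. It is invariant under left translations because $\int_\sigma x\,dy=\int_\sigma dz=0$.

The projection of $\sigma$ to the $(y,z)$-plane is its \emph{front}. Note that $\mu_2(\sigma)=\int_\sigma y\,dz$ is the signed area enclosed by the front.

\begin{exam}\label{exam: eight}
Join the points
\begin{gather*}
(0,0,0),\ (1,0,0),\ (1,1,1),\ (0,1,1),\\
(0,0,1),\ (-1,0,1),\ (-1,1,0),\ (0,1,0)
\end{gather*}
cyclically by straight segments. The result is a simple closed horizontal curve. Its projection to the $(x,y)$-plane runs around two adjacent unit squares in opposite directions, and its moment is $(1,0)$.
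\end{exam}

We call a closed horizontal curve $\sigma\colon[0,1]\to\IH$ a \emph{$\rho$-loop} if
\[
d(\sigma(s),\sigma(t))\leq\rho\,|s-t|^{2/3}\quad\text{for all }s,t.
\]
Such a curve is Lipschitz, but its Lipschitz constant will never enter the estimates. The next lemma says that integrals over a small loop are governed by its moment. The coefficient of the moment in the last item is given by Rumin's second order differential \cite{Rum94}, but we do not need this.

\begin{lem}\label{lem: small loops}
Let $\sigma$ be a $\rho$-loop with $\rho\leq1$, based at $p=(x_0,y_0,z_0)$.
\begin{enumerate}
\item We have $|\mu(\sigma)|\leq C\rho^3$.
\item Let $\beta$ be a smooth $1$-form on the $(y,z)$-plane with $d\beta=k\,dy\wedge dz$. If $|x_0|\leq1$, then
\[
\Bigl|\int_\sigma\beta\Bigr|\leq\|k\|_\infty|\mu_2(\sigma)|+C\rho^4\|\nabla k\|_\infty .
\]
\item Let $\theta$ be a smooth $1$-form on $\IR^3$. Then $\bigl|\int_\sigma\theta\bigr|\leq C'(|\mu(\sigma)|+\rho^4)$, where $C'$ depends only on $\theta$ and on a bound for $p$.
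\end{enumerate}
\end{lem}

\begin{proof}
Write $\sigma=p\cdot\sigma'$ with $\sigma'=(x,y,z)$. By \eqref{eq: box}, the curve $\sigma'$ stays in the box $|x|,|y|\leq\rho$, $|z|\leq\rho^2$, and $[x],[y]\leq\rho$, $[z]\leq2\rho^2$. The first item follows from \eqref{eq: young}.

For the second item, left translation by $p$ acts on the $(y,z)$-plane by the area-preserving map $(y,z)\mapsto(y_0+y,\,z_0+z+x_0y)$. Let $k'$ be the pullback of $k$, so that $\|\nabla k'\|_\infty\leq2\|\nabla k\|_\infty$. Up to an exact form, the pullback of $\beta$ is
\[
k'(0,0)\,y\,dz-P\,dy,\qquad P(y,z)=\int_0^z\bigl(k'(y,\zeta)-k'(0,0)\bigr)\,d\zeta .
\]
The first term integrates to $k'(0,0)\mu_2(\sigma)$. On the box we have $|P_y|\leq C\rho^2\|\nabla k\|_\infty$ and $|P_z|\leq C\rho\|\nabla k\|_\infty$. Thus $[P\circ\sigma']\leq C\rho^3\|\nabla k\|_\infty$, and \eqref{eq: young} bounds the second term.

For the third item, the pullback of $\theta$ under left translation by $p$ agrees on horizontal curves with a smooth form $g\,dx+h\,dy$. Subtract from $g$ and $h$ the terms of their Taylor series which involve $1,x,y,x^2,xy,y^2,z$. On the box, the remainders have $x$- and $y$-derivatives of size $O(\rho^2)$ and $z$-derivative of size $O(\rho)$. As before, they contribute $O(\rho^4)$.

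A monomial in $x,y$ of degree at most two, multiplied by $dx$ or $dy$, integrates to a linear combination of $\int x\,dy=0$, $\mu_1$ and $\mu_2$. Finally, $\int z\,dx=-2\mu_1$ and $\int z\,dy=-\mu_2$.
\end{proof}

\subsection{Loops whose front almost cancels}

A horizontal curve can be recovered from its front, since $x=dz/dy$ is the slope. One may thus hope that $\mu_1$ is small whenever the front nearly cancels itself. The following inequality makes this precise, uniformly for all $1$-loops.

\begin{prop}\label{prop: front}
Let $\sigma$ be a $1$-loop based at the origin. Suppose that
\[
\Bigl|\int_\sigma\beta\Bigr|\leq E_0\|k\|_\infty+E_1\|\nabla k\|_\infty
\]
for all smooth $1$-forms $\beta$ on the $(y,z)$-plane, where $d\beta=k\,dy\wedge dz$. Then for every $0<\eps\leq1$ we have
\[
|\mu_1(\sigma)|\leq C\bigl(\eps+\eps^{-17}E_0+\eps^{-29}E_1\bigr).
\]
\end{prop}

\begin{proof}
Write $\sigma=(x,y,z)$, so that $|x|\leq1$, $[x],[y]\leq1$ and $[z]\leq2$. We construct a small function $G(y,z)$ whose $z$-derivative is $1$ on most of the front, and then integrate $d(xG)$.

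\emph{Step 1: the front is thin.} Divide $[0,1]$ into $N=\lceil\eps^{-9}\rceil$ equal intervals, and let $(x_i,y_i,z_i)$ be the initial points of the corresponding arcs. Each arc stays within distance $\eps^6$ of its initial point. By \eqref{eq: box}, the closed $\eps^{12}$-neighbourhood of the front is covered by the parallelograms
\[
\Pi_i=\bigl\{(y,z)\ :\ |y-y_i|\leq2\eps^6,\ |z-z_i-x_i(y-y_i)|\leq3\eps^{12}\bigr\}.
\]
Choose a smooth function $0\leq\chi\leq1$ which is supported in this neighbourhood, equals $1$ on the front, and satisfies $|\nabla^j\chi|\leq C\eps^{-12j}$ for $j\leq3$.

\emph{Step 2: few levels are crowded.} Let $\nu(y)$ be the number of indices $i$ with $|y-y_i|\leq3\eps^6$. Then $\int\nu=6\eps^6N\leq12\eps^{-3}$. Hence the set $B=\{y:\nu(y)>\eps^{-5}\}$ has measure at most $12\eps^2$.

Choose a smooth function $0\leq\phi\leq1$ on $\IR$ which equals $1$ outside $B$, is supported within distance $\eps^6$ of $\IR\setminus B$, and satisfies $|\phi^{(j)}|\leq C\eps^{-6j}$ for $j\leq3$. If $y$ lies in the support of $\phi$, then the line $\{y\}\times\IR$ meets at most $\eps^{-5}$ parallelograms. It therefore meets the support of $\chi$ in a set of length at most $6\eps^7$.

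\emph{Step 3: the test function.} Put
\[
G(y,z)=\phi(y)\int_{-\infty}^z\chi(y,\zeta)\,d\zeta .
\]
By Step 2 we have $|\partial_y^jG|\leq C\eps^{7-12j}$ for $j\leq3$. Moreover, $G_z=\phi\chi$ gives $|\partial_y^jG_z|\leq C\eps^{-12j}$. In particular,
\[
|G|\leq C\eps^7,\qquad|\nabla G|\leq C\eps^{-5},\qquad|G_{yy}|\leq C\eps^{-17},\qquad|\nabla G_{yy}|\leq C\eps^{-29}.
\]
Along $\sigma$ we have $G_z=\phi(y)$ and $x\,dy=dz$. Thus $\int_\sigma d(xG)=0$ becomes
\[
\int_\sigma x^2\phi(y)\,dy=-\int_\sigma G\,dx-\int_\sigma G_y\,dz .
\]
By Lemma~\ref{lem: interpolation}, the first integral on the right is at most $C\sqrt{\eps^7\eps^{-5}}=C\eps$ in absolute value. The hypothesis, applied to $\beta=G_y\,dz$ and $k=G_{yy}$, bounds the second by $C(\eps^{-17}E_0+\eps^{-29}E_1)$.

\emph{Step 4: the crowded levels.} The function $\Phi(y)=\int_{-\infty}^y(1-\phi)$ is $1$-Lipschitz and bounded by $12\eps^2$. Integration by parts and Lemma~\ref{lem: interpolation} give
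\[
\Bigl|\int_\sigma x^2\bigl(1-\phi(y)\bigr)\,dy\Bigr|=\Bigl|\int_\sigma\Phi(y)\,d(x^2)\Bigr|\leq C\eps .
\]
Adding this to the estimate of Step 3 proves the claim.
\end{proof}

\subsection{Maps on a dyadic grid}

A \emph{square of level $j$} is one of the $4^j$ dyadic squares of side $2^{-j}$ in $Q_0=[0,1]^2$. Let $S_n$ be the union of the boundaries of the squares of level $n$. Boundaries of squares are traversed anticlockwise at constant speed, starting from the lower left corner.

Scaling alone bounds the moment below by $CK^3$. We gain a power of the number of scales.

\begin{prop}\label{prop: grid}
Let $n\geq1$, and let $f\colon S_n\to\IH$ be a Lipschitz map with $d(f(u),f(v))\leq K|u-v|^{2/3}$ for all $u,v$. Then
\[
|\mu(f|_{\partial Q_0})|\leq CK^3n^{-1/37}.
\]
\end{prop}

\begin{proof}
After a dilation we may assume $K=1/4$. For a square $Q$ of level $j\leq n$, the curve $f|_{\partial Q}$ is then a $2^{-2j/3}$-loop. Let $m_j\colon Q_0\to\IR^2$ be the function which takes the value $\mu(f|_{\partial Q})/|Q|$ on each such $Q$.

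Interior edges cancel when a square is subdivided. So $m_0,\dots,m_n$ is a martingale for the dyadic filtration, and $|m_j|\leq C$ by Lemma~\ref{lem: small loops}(1). In particular we may assume that $n$ is large. Put
\[
\eps=n^{-1/37},\qquad J=\lceil45\log_2(1/\eps)\rceil .
\]
We claim that for every square $Q$ of level $j\leq n-J$,
\begin{equation}\label{eq: oscillation}
\bigl|m_j|_Q\bigr|\leq C\eps+C\eps^{-17}\,\frac1{|Q|}\int_Q|m_{j+J}-m_j| .
\end{equation}

Compose $f$ with a left translation, a rotation and the dilation by $2^{2j/3}$. We can arrange that $\sigma=f|_{\partial Q}$ becomes a $1$-loop based at the origin, with moment $\bigl(\bigl|m_j|_Q\bigr|,0\bigr)$. The $4^J$ squares $Q'\subset Q$ of level $j+J$ now give $2^{-2J/3}$-loops $\sigma_{Q'}$, whose base points satisfy $|x_0|\leq1$.

Up to the chosen rotation, $\mu(\sigma_{Q'})$ equals $4^{-J}m_{j+J}|_{Q'}$. Since the second component of $\mu(\sigma)$ is zero, we obtain
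\[
E_0:=\sum_{Q'}|\mu_2(\sigma_{Q'})|\leq\frac1{|Q|}\int_Q|m_{j+J}-m_j| .
\]
Summing Lemma~\ref{lem: small loops}(2) over all $Q'$ shows that $\sigma$ satisfies the hypothesis of Proposition~\ref{prop: front} with this $E_0$ and with
\[
E_1=C\,4^J\,2^{-8J/3}=C\,2^{-2J/3}\leq C\eps^{30}.
\]
This proves \eqref{eq: oscillation}.

The differences $m_{(i+1)J}-m_{iJ}$ with $0\leq i<\lfloor n/J\rfloor$ are orthogonal in $L^2(Q_0)$, and their sum is bounded. Hence there is some $j\leq n-J$ with $\|m_{j+J}-m_j\|_2\leq C\sqrt{J/n}$. Integrating \eqref{eq: oscillation} for this $j$ gives
\[
|m_0|\leq\|m_j\|_1\leq Cn^{-1/37}+Cn^{17/37-1/2}\sqrt{\log n}\leq Cn^{-1/37}.\qedhere
\]
\end{proof}

Since $\omega_\gamma(r)\leq C_\gamma r^{3/5}$ for bounded $r$, a map of modulus $\omega_\gamma$ on a compact space is $3/5$-H\"older as a map to $\IR^3$. So the integral in the next statement is defined.

\begin{prop}\label{prop: vanishing}
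Let $f\colon Q_0\to\IH$ have modulus $\omega_\gamma$ with $0\leq\gamma<1/111$. Then every smooth $1$-form $\theta$ on $\IR^3$ has integral zero along $f|_{\partial Q_0}$.
\end{prop}

\begin{proof}
In this proof the constants may depend on $f$, $\gamma$ and $\theta$. Let $f_n\colon S_n\to\IH$ agree with $f$ on the vertices of the grid and be a geodesic of constant speed on each edge. Then $f_n$ is Lipschitz, and
\[
d(f_n(u),f_n(v))\leq K_n|u-v|^{2/3},\qquad K_n=Cn^\gamma .
\]
Indeed, for $|u-v|\geq2^{-n}$ one passes to nearby vertices. Otherwise $u$ and $v$ lie on the same edge or on two edges with a common vertex, where $f_n$ has speed at most $Cn^\gamma2^{n/3}$.

The same argument bounds the $3/5$-H\"older norms of the $f_n$ uniformly. As $f_n\to f$ uniformly on $\partial Q_0$, it suffices to show that the integral of $\theta$ along $f_n|_{\partial Q_0}$ tends to zero.

Let $Q$ be a square of level $j=\lfloor n/2\rfloor$. Proposition~\ref{prop: grid}, rescaled to $Q$, gives $|\mu(f_n|_{\partial Q})|\leq C\,4^{-j}K_n^3n^{-1/37}$. Moreover, $f_n|_{\partial Q}$ is a $\rho$-loop with $\rho=4K_n2^{-2j/3}$, and $\rho\leq1$ for large $n$. Summing Lemma~\ref{lem: small loops}(3) over these squares yields
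\[
\Bigl|\int_{f_n|_{\partial Q_0}}\theta\,\Bigr|\leq Cn^{3\gamma-1/37}+Cn^{4\gamma}2^{-2j/3}.
\]
The right-hand side tends to zero because $3\gamma<1/37$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm: rigid}}

The passage from vanishing integrals to trees is due to Z\"ust \cite{Zus15}. We give a short version of it, based on two classical facts.
\begin{itemize}
\item Collapsing each connected component of each fibre of $f$ to a point gives a factorisation $f=\bar f\circ\psi$ through a compact, connected and locally connected metric space $T$. Preimages of connected sets under $\psi$ are connected, and $\bar f$ is not constant on any connected set with more than one point \cite[Chapter~VIII]{Why42}.
\item Since $M$ is simply connected, it has the Phragm\'en--Brouwer property: if a closed set separates two points of $M$, then so does one of its components \cite[Chapter~II]{Wil49}.
\end{itemize}

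Let $u,u'\in M$ satisfy $f(u)\neq f(u')$. Every Lipschitz loop in $M$ bounds a Lipschitz disc. So by Proposition~\ref{prop: vanishing} the functional $I(\theta)=\int_{f\circ\tau}\theta$ does not depend on the Lipschitz path $\tau$ from $u$ to $u'$. Its support is therefore contained in the image of $f\circ\tau$ for every such $\tau$.

If $g$ is a smooth function which is $0$ near $f(u)$ and $1$ near $f(u')$, then $I(dg)=1$. Hence the support of $I$ contains a point $p\notin\{f(u),f(u')\}$. Every Lipschitz path from $u$ to $u'$ meets $f^{-1}(p)$, so this closed set separates $u$ from $u'$. One of its components does so as well, and this component is a fibre $\psi^{-1}(t_0)$.

Now suppose that $T$ contains a simple closed curve. Choose $u,u'$ with $f(u)\neq f(u')$ such that $\psi(u)$ and $\psi(u')$ lie on it, and let $t_0$ be as above. One of the two arcs from $\psi(u)$ to $\psi(u')$ avoids $t_0$. Its preimage is connected, contains $u$ and $u'$, and avoids $\psi^{-1}(t_0)$. This is a contradiction, so $T$ is a tree. \qed

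\section{Discs with a logarithmic loss}\label{sect: filling}

We first fill loops in the Cayley graph of the integral Heisenberg group. As in \cite{WY18}, a square is filled by cutting out many smaller squares, mapping the rest to a finer Cayley graph, and iterating. To stay at the exponent $2/3$, a loop dilated by $\lambda$ has to be filled with fewer than $\lambda^3$ small loops.

\subsection{Long relators}

The elements $a=(1,0,0)$ and $b=(0,1,0)$ generate the cocompact lattice $\Gamma=\IZ^3\subset\IH$. Let $[g,h]=ghg^{-1}h^{-1}$, and let $c$ abbreviate the word $[a,b]$. Then $\Gamma=\langle a,b\mid[a,c],[b,c]\rangle$. For an integer $A\geq1$ consider the set of words
\[
\cR_A=\bigl\{[a^i,c]^{\pm1},\ [b^i,c]^{\pm1}\ :\ 0\leq i\leq A\bigr\}.
\]
They are trivial in $\Gamma$ and have length at most $2A+8$. The words with $i=0$ are freely trivial and only serve as padding.

\begin{lem}\label{lem: words}
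Let $w(a,b)\in\cR_A$, and let $\lambda\geq1$ be an integer. In the free group, $w(a^\lambda,b^\lambda)$ is a product of at most $(A+4)\lambda^2$ conjugates of elements of $\cR_\lambda$.
\end{lem}

\begin{proof}
One application of a relator in $\cR_\lambda$ moves a single $c$ across $a^i$ or $b^i$ for any $i\leq\lambda$. In the free group we have $ab=cba$. Hence one application turns $a^ib=a^{i-1}cba$ into $c\,a^{i-1}b\,a$, and $\lambda$ applications turn $a^\lambda b$ into $c^\lambda ba^\lambda$.

For $0\leq j<\lambda$ we can thus pass from $c^{j\lambda}b^ja^\lambda b^{\lambda-j}$ to $c^{(j+1)\lambda}b^{j+1}a^\lambda b^{\lambda-j-1}$ with $2\lambda$ applications. Altogether, $2\lambda^2$ applications turn $[a^\lambda,b^\lambda]$ into $c^{\lambda^2}$.

Let $w=[a^i,c]$; the other cases are the same. With $4\lambda^2$ applications we turn $w(a^\lambda,b^\lambda)$ into $[a^{i\lambda},c^{\lambda^2}]$. Another $i\lambda^2\leq A\lambda^2$ applications make this word trivial.
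\end{proof}

We also need a standard consequence of van Kampen's lemma \cite[Section~4]{Bri02}. If a word $w$ is freely equal to a product of $N$ conjugates of relators of length at most $B$, then there is such an expression with at most $N$ factors in which all conjugating words have length at most $|w|+NB$.

Let $\cG_r$ be the Cayley graph of $(\Gamma,\{a,b\})$ with edges of length $r$. It maps to $\IH$ by a $1$-Lipschitz map, which sends the vertex $g$ to $\delta_r(g)$ and the edges to horizontal segments. A word and an initial vertex determine a path in $\cG_r$. The curve in $\IH$ given by $w(a,b)$ in $\cG_r$ is also given by $w(a^\lambda,b^\lambda)$ in $\cG_{r/\lambda}$.

\subsection{Subdividing a cell}

All squares in this section have sides parallel to the axes, and their boundaries are again traversed anticlockwise from the lower left corner.

\begin{lem}\label{lem: frame}
Let $Q'\subset Q$ be concentric squares of sides $\ell/2\leq\ell'<\ell$, and put $\eta=(\ell-\ell')/2$. Let $\sigma\colon\partial Q\to\cG_r$ and $\sigma'\colon\partial Q'\to\cG_r$ be $\Lambda$-Lipschitz loops of length at most $L$. Suppose that $\sigma$ is homotopic to $g\sigma'g^{-1}$ relative to its base point, where $g$ is a path of length at most $L$.

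Then $\sigma$ and $\sigma'$ extend to a $C(\Lambda+L/\eta)$-Lipschitz map from the frame between the two squares to $\cG_r$, whose image has diameter at most $CL$.
\end{lem}

\begin{proof}
Identify the frame with $\partial Q\times[0,\eta]$ by radial projection; the bi-Lipschitz constant is absolute. Lift $\sigma$ and $g$ from a common point to the universal cover of $\cG_r$, which is a simplicial tree. Lift $\sigma'$ from the end of the lift of $g$.

By assumption, one deck transformation sends the initial points of both lifted loops to their end points. Corresponding points of the two lifts are at distance at most $3L$, and we join them by geodesics of constant speed. The resulting homotopy descends to the frame. The Lipschitz bound follows from the convexity of the metric of a simplicial tree.
\end{proof}

Put
\[
R_k=(k!)^{-3},\qquad r_k=(k!)^{-2}=R_k^{2/3}.
\]
A \emph{$k$-cell} is a square of side $R_k$ together with a map from its boundary to $\cG_{r_k}$ which runs at constant speed along a word in $\cR_{k^2}$.

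\begin{prop}\label{prop: subdivision}
Let $Q$ be a $k$-cell with $k\geq8$, and put $q=k+1$. Then there are disjoint $(k+1)$-cells in the interior of $Q$ and a map from the complement of their interiors to $\IH$ with the following properties.
\begin{enumerate}
\item It extends the boundary maps of $Q$ and of the smaller cells.
\item It is $Cq^{15}R_{k+1}^{-1/3}$-Lipschitz.
\item Its image has diameter at most $Cq^{14}r_{k+1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\lambda=q^2=r_k/r_{k+1}$. In $\cG_{r_{k+1}}$, the boundary of $Q$ is a loop at a vertex $p$, given by a word $w'=w(a^\lambda,b^\lambda)$ of length at most $Cq^4$. Put $m=\lceil q^2\sqrt{k^2+4}\,\rceil$. Since $k\geq8$, we have
\[
q^2k\leq m\leq q^2\bigl(k+\tfrac12\bigr)=q^3\bigl(1-\tfrac1{2q}\bigr).
\]
By Lemma~\ref{lem: words} and the consequence of van Kampen's lemma stated after it, we can write
\begin{equation}\label{eq: product}
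w'=\prod_{i=1}^{m^2}g_iw_ig_i^{-1},\qquad w_i\in\cR_{q^2},\quad|g_i|\leq Cq^8,
\end{equation}
after padding with trivial factors.

Let $Q'$ be the square concentric with $Q$ which consists of $m\times m$ tiles of side $R_{k+1}(1+\frac1{4q})$. As $R_k=q^3R_{k+1}$, the side of $Q'$ lies between $R_k/2$ and $R_k(1-\frac1{4q})$. In the centre of each tile place a square of side $R_{k+1}$. The complement of these small squares in $Q$ consists of $m^2+1$ frames, each of width at least $R_{k+1}/(8q)$.

Split the product \eqref{eq: product} into $m$ consecutive blocks of $m$ factors. Assign the blocks to the columns of tiles from left to right, and the factors in a block to the tiles of its column from bottom to top. Send all vertical edges of the tiles and the top side of $Q'$ to $p$. Along the bottom edge of a tile, run at constant speed through the product of its own factor and the factors above it in its column. This is a loop at $p$.

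The boundary of the tile with index $i$ now reads a word freely equal to $g_iw_ig_i^{-1}$, and the boundary of $Q'$ reads a word freely equal to $w'$. We make the small square in this tile a $(k+1)$-cell by using the word $w_i$, starting at the end of the path $g_i$.

All loops and paths involved have length at most $L=Cq^{14}r_{k+1}$, and all boundary maps are $CL/R_{k+1}$-Lipschitz. Lemma~\ref{lem: frame} extends the map over each frame with Lipschitz constant at most
\[
CqL/R_{k+1}=Cq^{15}R_{k+1}^{-1/3}.
\]
The image of each frame contains $p$, which gives the bound on the diameter. Finally, a segment which crosses a small square can be diverted along its boundary at the cost of at most doubling its length. Hence the Lipschitz bound holds on the union of the frames.
\end{proof}

\begin{prop}\label{prop: graph loops}
Every Lipschitz map from the boundary of a square to $\cG_1$ extends to a map from the square to $\IH$ with modulus $\omega_{16}$.
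\end{prop}

\begin{proof}
The constants may now depend on the given loop. After a dilation we regard it as a loop in $\cG_{r_8}$. It is freely homotopic to the loop of a word which is trivial in $\Gamma$. For some $m$, this word is a product of $m^2$ conjugates of elements of $\cR_{64}$.

Rescale the square to have side $4mR_8$, and use the construction of the previous proof with tiles of side $2R_8$. This extends the loop to a Lipschitz map on the complement of $m^2$ disjoint $8$-cells. Now apply Proposition~\ref{prop: subdivision} to all $k$-cells for $k=8,9,\dots$ in turn.

Let $P_k$ be the complement of the interiors of the $(k+1)$-cells. We obtain a map $f$ on the dense set $P=\bigcup_kP_k$. Put $q=k+1$. Diverting segments as before, we see that $f$ is $Cq^{15}R_{k+1}^{-1/3}$-Lipschitz on $P_k$. The part of $P$ in a $(k+1)$-cell has an image of diameter at most
\[
C\sum_{j\geq q}(j+1)^{14}r_{j+1}=C\sum_{j\geq q}(j+1)^{12}r_j\leq Cq^{12}r_{k+1}.
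\]

Let $u,v\in P$ satisfy $R_{k+1}\leq|u-v|<R_k$ with $k\geq8$. If one of these points lies in a $(k+1)$-cell, replace it by a point on the boundary of that cell, at distance at most $R_{k+1}$. The two bounds above give
\[
d(f(u),f(v))\leq Cq^{15}R_{k+1}^{-1/3}|u-v|+Cq^{12}R_{k+1}^{2/3}\leq Cq^{16}|u-v|^{2/3},
\]
where we used $|u-v|\leq q^3R_{k+1}$. Since $|u-v|<R_k\leq2^{-k}$, we have $q\leq C\log(e+1/|u-v|)$. Pairs with $|u-v|\geq R_8$ cause no problem because $f$ is bounded. Thus $f$ has modulus $\omega_{16}$ on $P$, and it extends to the square because $\IH$ is complete.
\end{proof}

\begin{rem}
The relators $[a^A,c]$ describe long thin rectangles in a vertical plane. After a dilation such a rectangle is tiled by parallel rectangles, and only its two ends require cells in other directions. This is the meaning of the terms $A\lambda^2$ and $4\lambda^2$ in Lemma~\ref{lem: words}. Proposition~\ref{prop: front} shows that some cells in other directions are unavoidable. Their proportion can only be made small by using loops whose H\"older norm is large compared with their moment.
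\end{rem}

\subsection{Proof of Theorem~\ref{thm: flexible}}

Let $\sigma\colon\IR/\IZ\to\IH$ be Lipschitz; the constants may depend on $\sigma$. The disc is bi-Lipschitz equivalent to the cylinder $\IR/\IZ\times[0,1]$ with a square glued to its top. Decompose $\IR/\IZ\times(0,1]$ into the rectangles
\[
[i2^{-j},(i+1)2^{-j}]\times[2^{-j-1},2^{-j}],\qquad j\geq0,\quad0\leq i<2^j,
\]
and call $j$ the level of such a rectangle. We regard each as a pentagon whose vertices are of the form $(i'2^{-j'},2^{-j'})$ with $j'\in\{j,j+1\}$.

Send each point $(i2^{-j},2^{-j})$ to a vertex of $\cG_{2^{-j}}$ within distance $C2^{-j}$ of $\sigma(i2^{-j})$. If the lower end point of an edge of the decomposition has height $2^{-j}$, send the edge at constant speed to a shortest edge path in $\cG_{2^{-j}}$. These paths have boundedly many edges, because the word metric on $\Gamma$ is quasi-isometric to $d$.

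The boundary of a rectangle of level $j$ is thereby mapped to $\cG_{2^{-j-1}}$. Up to rescaling and left translation, only finitely many boundary maps occur. We fix an extension of each of them by Proposition~\ref{prop: graph loops}, and we fill the top square in the same way. On a rectangle of level $j$, the resulting map $f$ satisfies
\[
d(f(u),f(v))\leq C2^{-j}\omega_{16}(2^j|u-v|)\leq C\omega_{16}(|u-v|).
\]
The first of these bounds also shows that $d(f(t,s),\sigma(t))\leq Cs$. We put $f(t,0)=\sigma(t)$.

Consider two points at a small distance $r$. If one of them has height at most $4r$, their images are at distance at most $Cr\leq C\omega_{16}(r)$. Otherwise a shortest path between them passes through boundedly many pieces of the decomposition, and the estimate on each piece applies. Hence $f$ has modulus $\omega_{16}$. \qed

\begin{proof}[Proof of Corollary~\ref{cor: threshold}]
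Suppose that a disc of modulus $\omega_\gamma$ with $\gamma<1/111$ is injective on its boundary. In the factorisation of Theorem~\ref{thm: rigid}, the boundary would then map to a simple closed curve in a tree. This proves the first item.

Applied to the loop of Example~\ref{exam: eight}, the first item rules out $\alpha\geq2/3$ in the second item and gives the lower bound in the third. The remaining assertions follow from Theorem~\ref{thm: flexible}, since a map on the disc with modulus $\omega_{16}$ is $\alpha$-H\"older for every $\alpha<2/3$.
\end{proof}

\begin{thebibliography}{BGM24}

\bibitem[BGM24]{BGM24}
A.~Berdnikov, L.~Guth and F.~Manin, \emph{Degrees of maps and multiscale geometry}, Forum Math. Pi \textbf{12} (2024), e2.

\bibitem[Bri02]{Bri02}
M.~R. Bridson, \emph{The geometry of the word problem}, in: Invitations to Geometry and Topology, Oxford Univ. Press, 2002, 29--91.

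\bibitem[Gro96]{Gro96}
M.~Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996, 79--323.

\bibitem[LDZ13]{LDZ13}
E.~Le~Donne and R.~Z\"ust, \emph{Some properties of H\"older surfaces in the Heisenberg group}, Illinois J. Math. \textbf{57} (2013), 229--249.

\bibitem[Rum94]{Rum94}
M.~Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. \textbf{39} (1994), 281--330.

\bibitem[WY14]{WY14}
S.~Wenger and R.~Young, \emph{Lipschitz homotopy groups of the Heisenberg groups}, Geom. Funct. Anal. \textbf{24} (2014), 387--402.

\bibitem[WY18]{WY18}
S.~Wenger and R.~Young, \emph{Constructing H\"older maps to Carnot groups}, arXiv:1810.02700.

\bibitem[Why42]{Why42}
G.~T. Whyburn, \emph{Analytic Topology}, Amer. Math. Soc. Colloq. Publ. 28, 1942.

\bibitem[Wil49]{Wil49}
R.~L. Wilder, \emph{Topology of Manifolds}, Amer. Math. Soc. Colloq. Publ. 32, 1949.

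\bibitem[You36]{You36}
L.~C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936), 251--282.

\bibitem[Z\"us15]{Zus15}
R.~Z\"ust, \emph{Some results on maps that factor through a tree}, Anal. Geom. Metr. Spaces \textbf{3} (2015), 73--92.

\end{thebibliography}

\end{document}
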